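\documentclass[10pt]{amsart}
\usepackage{amssymb,amscd}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathbf{f}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
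\newtheorem{question}[theorem]{Question}

\title[Superpolynomial growth of initial Betti numbers]
{Superpolynomial growth of the initial Betti numbers of an ideal in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Buchsbaum--Eisenbud--Horrocks conjecture predicts that the minimal free resolution of an ideal of large height is large from its first steps on. We prove a superpolynomial bound of this kind for every ideal in every Noetherian local ring of residue characteristic $p>0$. If the ideal has height $c$ and $2\le w\le c$, then the Betti numbers $\beta_0,\ldots,\beta_w$ of its quotient ring sum to at least $2^{\sqrt{w/\log_2 w}/(16p^2)}$.

More precisely, this sum is at least exponential in $w$, at a rate that depends only on $p$ and, logarithmically, on the number of generators. Neither a grading nor finite projective dimension is assumed.
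\end{abstract}

\maketitle

\section{Introduction and the main results}

How small can the first steps of a minimal free resolution be? Let $S$ be a Noetherian local ring with residue field $k$, and let $M\ne0$ be a finitely generated $S$-module. Write $\beta_i(M)=\dim_k\Tor_i^S(M,k)$, and set
$$
B_w(M):=\beta_0(M)+\beta_1(M)+\cdots+\beta_w(M).
$$
Homogeneous ideals in $k[x_1,\ldots,x_r]$ are included by localizing at the origin. All logarithms are to base $2$. The central conjecture about lower bounds is the following.

\begin{conjecture}[Buchsbaum--Eisenbud \cite{BE}, Horrocks {\cite[Problem 24]{Ha}}]
\label{BEH}
If $M$ has finite projective dimension and $\Ann M$ has height $c$, then $\beta_i(M)\ge\binom ci$ for all $i$.
\end{conjecture}

It would give $B_w(M)\ge 2^w$ for all $w\le c$. For arbitrary ideals, however, we know of no published answer even to the following much weaker question, with $w=c/2$, say.

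\begin{question}
\label{main-question}
Let $I$ be an ideal of height $c$, and let $w\le c$. Must $B_w(S/I)$ grow faster than every polynomial in $w$?
\end{question}

We answer this affirmatively whenever $k$ has positive characteristic.

\begin{theorem}
\label{main-theorem}
Let $S$ be a Noetherian local ring of residue characteristic $p>0$, and let $I$ be a proper ideal of height $c$. Then for $2\le w\le c$ one has
$$
\log B_w(S/I)\ \ge\ \frac{1}{16p^2}\sqrt{\frac{w}{\log w}}.
$$
\end{theorem}

This comes from a bound that is exponential in $w$ and takes the number of generators into account.

\begin{theorem}
\label{exponential-theorem}
Let $S$ and $I\neq 0$ be as above, let $I$ have $g$ minimal generators, and let $q=p^m$ be the smallest power of $p$ with $q\ge4\log(g+1)$. Then for $0\le w\le c$ one has
$$
\log B_w(S/I)\ \ge\ \frac1{pm}\left\lfloor\frac{w}{2q}\right\rfloor .
$$
\end{theorem}

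For fixed $p$ and $w\ge 2q$, the right side has order $w/(\log g\,\log\log g)$. Suppose, for example, that $g$ is bounded by a fixed power of $c$ and that $w$ is a fixed fraction of $c$. Then $\log B_w$ is at least of order $c/(\log c\,\log\log c)$, while for a complete intersection it is at most $c$. Another consequence is that Betti numbers cannot remain polynomial in the height for long.

\begin{corollary}
\label{polynomial-corollary}
Fix $p$ and $A>0$, and let $c\ge4$. In the setting of Theorem~\ref{main-theorem}, if $\beta_i(S/I)\le c^A$ for all $i\le w$, then
$w=O\big((\log c)^2\log\log c\big)$, with a constant depending only on $p$ and $A$.
\end{corollary}

These results do not prove Conjecture~\ref{BEH}. They bound partial sums rather than single Betti numbers, they are of interest only for large $c$, and they say nothing in residue characteristic zero.

Much more is known for special ideals. For multigraded modules, Conjecture~\ref{BEH} and stronger statements are due to Charalambous \cite{Ch}, Santoni \cite{Sa}, and Brun and R\"omer \cite{BR}. Nagel and Reiner \cite{NR} asked for far larger bounds for monomial ideals generated in one degree, in terms of the number of generators, and Goff \cite{Go} proved their conjecture on bipartite edge ideals. Their problem was our starting point, and Theorem~\ref{exponential-theorem} shares its use of $g$ as a parameter. Erman \cite{Er} treated graded modules of small regularity; see \cite{BHW} for recent cases in codimensions five and six, and \cite{BG} for a survey.

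Without such hypotheses, the basic tool for single Betti numbers is the syzygy theorem of Evans and Griffith \cite{EG}, whose bounds are linear. Bruns \cite{Br} constructed ideals of height two and arbitrarily large projective dimension whose Betti sequences begin $1,3,5,7,\ldots$; see \cite[\S3]{BG}. So height cannot be replaced by projective dimension in our theorems.

A second line of work concerns the sum of \emph{all} the Betti numbers. The bound $\sum_i\beta_i\ge2^c$, for modules of finite projective dimension over rings containing a field, is due to Walker \cite{W} and to VandeBogert and Walker \cite{VW}. VandeBogert \cite{V} extended it to complexes over regular rings of characteristic two, by comparing a tensor square with a Frobenius pullback through a Tate construction. This is the closest earlier work, and we borrow that comparison. These arguments use the entire resolution and do not say where its large terms lie. The new step here is to confine the comparison to an initial segment. We base change the resolution to a ring of much smaller dimension, where it is no longer exact, and study how fast its homology grows.

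The paper is organized as follows.

Part I introduces the rings used for this base change, which we call \emph{test algebras}. Its main result (Theorem~\ref{growth-theorem}) says that, for a complex of small ranks over an $n$-dimensional test algebra, the length of the homology must increase by a factor of nearly $p^n$ whenever the homological degree is multiplied by about $p$.

Part II shows that the homology of a base-changed resolution cannot keep increasing. It has a ceiling (Proposition~\ref{ceiling}), and its zeroth homology is already not far below that ceiling (Proposition~\ref{floor}). This gives the theorems above, a version for modules with few generators (Theorem~\ref{module-theorem}), and an asymptotically sharp bound for bounded Betti sequences in residue characteristic two (Corollary~\ref{bounded-corollary}).

The Epilogue lists the questions left open. The Appendix proves a lemma on Tate complexes and constructs test algebras over singular rings. The second of these is not needed for polynomial rings over a field.

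\section{PART I. Tensor powers and the growth of homology}

\subsection{The Tate complex}

Throughout Part I, $P$ is a commutative ring of prime characteristic $p$, not necessarily Noetherian, and tensor products are over $P$. We write $\Phi$ for base change along the Frobenius map of $P$. Thus $\Phi(P/J)=P/J^{[p]}$ for an ideal $J$.

Let $C$ be the cyclic group of order $p$, with generator $\sigma$. In $P[C]$ put
$$
\nu:=1+\sigma+\cdots+\sigma^{p-1}=(\sigma-1)^{p-1}.
$$

\begin{definition}
Let $X$ be a bounded complex of $P[C]$-modules. Its \emph{Tate complex} $T(X)$ is the total complex of the double complex
$$
\cdots\xleftarrow{\ \sigma-1\ }X\xleftarrow{\ \ \nu\ \ }X\xleftarrow{\ \sigma-1\ }X\xleftarrow{\ \ \nu\ \ }\cdots
$$
with one copy of $X$ in each column $a\in\Z$. The map from column $a$ to column $a-1$ is $\sigma-1$ for odd $a$ and $\nu$ for even $a$. The columns $a<0$ form a subcomplex $T^-(X)$, and we set $T^+(X):=T(X)/T^-(X)$.
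\end{definition}

As $X$ is bounded, each total degree meets only finitely many columns.

\begin{lemma}
\label{column-lemma}
Let $X$ be as above and let $N\in\Z$.
\begin{enumerate}
\item[(i)] $H_N(T^+(X))$ has a finite filtration whose factors are subquotients of the modules $H_j(X)$ with $j\le N$, one for each $j$.
\item[(ii)] If $H_j(X)=0$ for all $j>N$, then $H_N(T(X))\to H_N(T^+(X))$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter by columns. In total degree $N$, column $a$ contributes a subquotient of $H_{N-a}(X)$. Taking $a\ge0$ gives (i). Taking $a<0$ shows that $H_N(T^-(X))=0$ in the situation of (ii), and the long exact sequence finishes the proof.
\end{proof}

We apply this to $X=G^{\otimes p}$, where $G$ is a complex of $P$-modules and $\sigma$ permutes the factors cyclically with the usual signs.

\begin{proposition}
\label{tate-proposition}
Assume that the Frobenius map of $P$ is flat, and let $N\in\Z$. For bounded complexes $G$ of flat $P$-modules there is an isomorphism
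$$
\theta:\ \bigoplus_i\Phi\big(H_i(G)\big)\ \longrightarrow\ H_N\big(T(G^{\otimes p})\big),
$$
natural with respect to chain maps.
\end{proposition}

For $p=2$ and regular local rings, this is a graded form of \cite[Theorem E]{V}. The underlying construction goes back to Steenrod's reduced powers; see also \cite{Ka} and \cite[\S III.1]{NS}. We give a complete proof in Section~\ref{tate-appendix}.

\subsection{Test algebras}

Let $S$ be a Noetherian local ring of residue characteristic $p$, and let $I$ be a proper ideal of height $c$.

\begin{definition}
\label{test-definition}
A \emph{test algebra of dimension $n\ge1$} for $I$ is an $S$-algebra $P$ of characteristic $p$, together with a function $\lambda$ from isomorphism classes of $P$-modules to $[0,\infty]$, a sequence $\fb=f_1,\ldots,f_n$ in $IP$, and a real number $\rho>0$, satisfying the following.
\begin{enumerate}
\item[(a)] The Frobenius map of $P$ is flat, and every $P$-module has flat dimension at most $2n$.
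\item[(b)] The function $\lambda$ is additive on short exact sequences, $\lambda(0)=0$, and $\lambda(\Phi V)=p^n\lambda(V)$ for all $V$.
\item[(c)] One has $\lambda\big(P/(\fb)^j\big)=\rho\binom{j+n-1}{n}$ for all $j\ge1$, and the Koszul homology satisfies $\lambda\big(H_i(\fb;P)\big)=0$ for all $i>0$.
\item[(d)] There is an integer $a\ge0$ with $I^{j+a}P\subseteq(\fb)^j$ for all $j\ge0$.
\end{enumerate}
\end{definition}

\begin{example}[Regular rings]
\label{regular-example}
Let $S$ be regular of characteristic $p$, and let $1\le n\le c$. Localize at a minimal prime of $I$, extend the residue field to make it infinite, and factor out part of a regular system of parameters so as to reach dimension $n$. The result is a regular local ring $P$ in which $IP$ is primary to the maximal ideal. Let $\lambda$ be ordinary length, let $\fb$ generate a minimal reduction of $IP$, and put $\rho=\lambda(P/(\fb))$.

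Then (a) holds by Kunz's theorem \cite{Ku}. Condition (b) follows from (a) and the fact that $\Phi$ sends the residue field to a module of length $p^n$. Condition (c) holds because $\fb$ is a regular sequence, and (d) because it generates a reduction.
\end{example}

In general one replaces $P$ by a perfect closure and $\lambda$ by normalized length. The following is proven in Section~\ref{test-appendix}.

\begin{proposition}
\label{test-existence}
For every $n$ with $1\le n<c$, the ideal $I$ has a test algebra of dimension $n$.
\end{proposition}

\subsection{The growth inequality}

Fix a test algebra $P$ of dimension $n$; only properties (a) and (b) are used here. For a complex $G$ of finite free $P$-modules in nonnegative degrees, put
$$
L_b(G):=\sum_{i\le b}\lambda\big(H_i(G)\big),\qquad R_b(G):=\sum_{i\le b}\rank G_i .
$$
The next result is modelled on the Smith--Floyd inequalities \cite{Fl} for a map of prime period. Its point is that the right side involves only the degrees up to $N$.

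\begin{theorem}
\label{growth-theorem}
Let $G$ be a bounded complex of finite free $P$-modules in nonnegative degrees. For $b\ge0$ and $N=pb+2(p-1)n$ one has
$$
p^n\,L_b(G)\ \le\ R_N(G)^{p-1}\,L_N(G).
$$
\end{theorem}

\begin{proof}
The idea is to detect the homology of $G$ in degrees at most $b$ by mapping $G$ to a short complex $G'$. The ranks of $G'$ play no role.

\medskip\noindent
{\sf Step 1. Construction of $G'$.}
Adjoin free summands to $G$ in degrees at least $b+2$ so as to kill all homology above degree $b$. This gives an inclusion $G\subseteq G''$ that is an isomorphism on $H_i$ for $i\le b$. The part of $G''$ in degrees at least $b$ is a free resolution of $\coker(G''_{b+1}\to G''_b)$. Hence
$$
Q:=\coker\big(G''_{b+2n+1}\to G''_{b+2n}\big)
$$
is a $2n$-th syzygy module, and it is flat by (a). Let
$$
G':=\big(0\to Q\to G''_{b+2n-1}\to\cdots\to G''_0\to0\big).
$$
The induced map $G\to G'$ is an isomorphism on $H_i$ for $i\le b$, and $H_i(G')=0$ for $i>b$.

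The complex $(G')^{\otimes(p-1)}$ consists of flat modules in degrees at most $(p-1)(b+2n)$. Tensoring it with $G'$ shows that $(G')^{\otimes p}$ has no homology above degree $(p-1)(b+2n)+b=N$.

\medskip\noindent
{\sf Step 2. Detection.}
Proposition~\ref{tate-proposition} gives a commutative diagram
$$
\begin{CD}
\bigoplus_i\Phi H_i(G) @>{\cong}>> H_N\big(T(G^{\otimes p})\big) @>>> H_N\big(T^+(G^{\otimes p})\big)\\
@VVV @VVV @VVV\\
\bigoplus_{i\le b}\Phi H_i(G) @>{\cong}>> H_N\big(T((G')^{\otimes p})\big) @>>> H_N\big(T^+((G')^{\otimes p})\big).
\end{CD}
$$
The left vertical map is surjective. The lower right horizontal map is injective by Step 1 and Lemma~\ref{column-lemma}(ii). Therefore $\bigoplus_{i\le b}\Phi H_i(G)$ embeds in the image of the right vertical map. By (b) and Lemma~\ref{column-lemma}(i),
\begin{equation}
\label{smith}
p^nL_b(G)\ \le\ \lambda\big(H_N(T^+(G^{\otimes p}))\big)\ \le\ \sum_{j\le N}\lambda\big(H_j(G^{\otimes p})\big).
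\end{equation}

\medskip\noindent
{\sf Step 3. Counting.}
Write $G^{\otimes p}=Y\otimes G$ with $Y=G^{\otimes(p-1)}$, and filter by the degree in $Y$. This yields
$$
\lambda\big(H_j(G^{\otimes p})\big)\le\sum_{a=0}^{j}\rank(Y_a)\,\lambda\big(H_{j-a}(G)\big).
$$
Summing over $j\le N$, the right side of \eqref{smith} is at most $R_N(Y)L_N(G)$. Finally, $R_N(Y)\le R_N(G)^{p-1}$ because $G$ lies in nonnegative degrees.
\end{proof}

\begin{corollary}
\label{iterated-growth}
Let $G$ be as above, let $q=p^m$ with $m\ge1$, and put $w=2(q-1)n$. Then
$$
q^n\,L_0(G)\ \le\ R_w(G)^{(p-1)m}\,L_w(G).
$$
\end{corollary}

\begin{proof}
The numbers $b_j=2(p^j-1)n$ satisfy $b_0=0$, $b_m=w$, and $b_{j+1}=pb_j+2(p-1)n$. Apply Theorem~\ref{growth-theorem} with $b=b_0,\ldots,b_{m-1}$ in turn.
\end{proof}

\begin{remark}
Suppose that $G$ has nonzero homology of finite length over a regular local ring of characteristic two. Taking $b$ large in Theorem~\ref{growth-theorem} recovers the bound $\sum_i\rank G_i\ge2^n$ of \cite{V}. The Koszul complex shows that the factor $2^n$ cannot be increased.
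\end{remark}

\section{PART II. Lower bounds for Betti numbers}

In Sections~\ref{ceiling-section} and \ref{floor-section}, $M\ne0$ is a finitely generated $S$-module with minimal free resolution $\cF$, the ideal $I$ is its annihilator, and $(P,\lambda,\fb,\rho)$ is a test algebra of dimension $n$ for $I$.

\subsection{A ceiling for the homology}
\label{ceiling-section}

The exactness of $\cF$ enters only through the following estimate.

\begin{proposition}
\label{ceiling}
For all $i$ one has $\lambda\big(H_i(\cF\otimes_SP)\big)\le\rho\,\beta_i(M)$.
\end{proposition}

\begin{proof}
Put $G=\cF\otimes_SP$. Each element of $I$ acts null-homotopically on $\cF$, so each element of $IP$ acts null-homotopically on $G$. The cone of $f_1$ on $G$ is therefore isomorphic to $G\oplus G[1]$. Repeating this for $f_2,\ldots,f_n$ shows that $G$ is a direct summand of $G\otimes K$, where $K$ is the Koszul complex on $\fb$. Filtering $G\otimes K$ by the degree in $G$ gives
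$$
\lambda\big(H_i(G)\big)\le\lambda\big(H_i(G\otimes K)\big)\le\sum_{a}\beta_a(M)\,\lambda\big(H_{i-a}(K)\big).
$$
By (c), the last sum equals $\rho\,\beta_i(M)$.
\end{proof}

\begin{corollary}
\label{growth-against-ceiling}
If $q=p^m$ with $m\ge1$, and $w=2(q-1)n$, then
$$
q^n\,\lambda(M\otimes_SP)\ \le\ \rho\,B_w(M)^{(p-1)m+1}.
$$
\end{corollary}

\begin{proof}
Let $G$ be the part of $\cF\otimes_SP$ in degrees at most $w+1$. Then $L_0(G)=\lambda(M\otimes_SP)$ and $R_w(G)=B_w(M)$. Also $L_w(G)\le\rho B_w(M)$ by Proposition~\ref{ceiling}. Now apply Corollary~\ref{iterated-growth}.
\end{proof}

\subsection{A floor for the zeroth homology}
\label{floor-section}

It remains to compare $\lambda(M\otimes_SP)$ with $\rho$. We begin with a form of Lech's inequality \cite{Le}, proven by the familiar comparison of Frobenius powers with ordinary powers.

\begin{lemma}
\label{lech}
Let $s,t\ge1$, and let $J$ be an ideal of $P$ with $J^s\subseteq I^tP$. Then
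$$
\lambda(P/J)\ \ge\ \frac{\rho}{n!}\Big(\frac ts\Big)^n .
$$
\end{lemma}

\begin{proof}
Let $q$ be a large power of $p$ and put $j=t\lfloor q/s\rfloor-a$, with $a$ as in (d). Then
$J^{[q]}\subseteq J^q\subseteq I^{t\lfloor q/s\rfloor}P\subseteq(\fb)^j$.
By (b) and (c),
$$
q^n\lambda(P/J)=\lambda\big(P/J^{[q]}\big)\ge\rho\binom{j+n-1}{n}\ge\frac{\rho\,j^n}{n!}.
$$
Divide by $q^n$ and let $q\to\infty$.
\end{proof}

\begin{proposition}
\label{floor}\
\begin{enumerate}
\item[(i)] If $M=S/I$ and $I$ has $g$ generators, then for every $t\ge1$,
$$
\lambda(M\otimes_SP)\ \ge\ \frac{\rho\,t^n}{n!\,(g+1)^{t-1}}.
$$
\item[(ii)] If $M$ has $s$ generators, then $\lambda(M\otimes_SP)\ge\rho/(n!\,s^{n+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), note that $I^jP/I^{j+1}P$ is a quotient of $(P/IP)^{g^j}$. Hence
$$
\lambda(P/I^tP)\le(1+g+\cdots+g^{t-1})\,\lambda(P/IP)\le(g+1)^{t-1}\lambda(P/IP).
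$$
The left side is at least $\rho t^n/n!$ by Lemma~\ref{lech}.

For (ii), let $J=\Ann_P(M\otimes_SP)$. Acting on the generators embeds $P/J$ in $(M\otimes_SP)^s$, so $\lambda(P/J)\le s\,\lambda(M\otimes_SP)$. The standard properties of Fitting ideals give
$$
J^s\subseteq\Fitt_0(M\otimes_SP)=\Fitt_0(M)P\subseteq IP .
$$
Apply Lemma~\ref{lech} with $t=1$.
\end{proof}

\subsection{Proofs of the main results}

Combine Proposition~\ref{test-existence}, Corollary~\ref{growth-against-ceiling} and Proposition~\ref{floor}(i). The number $\rho$ cancels, leaving an inequality in which the test algebra no longer appears.

\begin{theorem}
\label{master}
Let $S$ be a Noetherian local ring of residue characteristic $p>0$, and let $I$ be a proper ideal of height $c$ with $g$ generators. Let $n,m,t$ be positive integers with $n<c$, and put $q=p^m$. Then
$$
(qt)^n\ \le\ n!\,(g+1)^{t-1}\,B_{2(q-1)n}(S/I)^{(p-1)m+1}.
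$$
\end{theorem}

Write $B_w=B_w(S/I)$ and $\ell=\log(g+1)\ge1$. It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{exponential-theorem}]
Put $n=\lfloor w/(2q)\rfloor$. If $n=0$ there is nothing to prove. Otherwise $1\le n<c$ and $2(q-1)n\le w$. Take $t=\lceil n/\ell\rceil$. Then
$$
(g+1)^{t-1}\le2^n\qquad\text{and}\qquad(qt)^n\ge(4n)^n\ge4^n\,n!,
$$
the second because $q\ge4\ell$. Theorem~\ref{master} now gives
$2^n\le B_w^{(p-1)m+1}\le B_w^{pm}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
Put $x=\sqrt{w/\log w}$, so that $x=w/(x\log w)$. We must show that $\log B_w\ge x/(16p^2)$. Since $B_w\ge\beta_0+\beta_1=g+1$, one always has $\log B_w\ge\ell\ge1$.

\medskip\noindent
{\sf Case 1.} $\ell\ge x$. Then $\log B_w\ge x$.

\medskip\noindent
{\sf Case 2.} $w<16px$. Then $x<16p/\log w\le16p$, and so $\log B_w\ge1>x/(16p)$.

\medskip\noindent
{\sf Case 3.} $\ell<x$ and $w\ge16px$. The number $q=p^m$ of Theorem~\ref{exponential-theorem} satisfies $q<4p\ell<4px\le w$. Hence $m\le\log w$, and
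$$
\left\lfloor\frac w{2q}\right\rfloor\ge\frac{w}{8px}-1\ge\frac{w}{16px}.
$$
That theorem gives $\log B_w\ge w/(16p^2x\log w)=x/(16p^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{polynomial-corollary}]
The hypothesis gives $B_w\le(w+1)c^A\le c^{A+2}$. By Theorem~\ref{main-theorem},
$w/\log w\le\big(16p^2(A+2)\log c\big)^2$, and the assertion follows.
\end{proof}

\subsection{Modules, and infinite resolutions}

Part (ii) of Proposition~\ref{floor} extends the superpolynomial bound to modules whose number of generators is at most $w^{1-\varepsilon}$, for any fixed $\varepsilon>0$.

\begin{theorem}
\label{module-theorem}
Let $S$ be a Noetherian local ring of residue characteristic $p>0$. Let $M\ne0$ have $s$ minimal generators and an annihilator of height $c$. Then for $2\le w\le c$ one has
$$
\log B_w(M)\ \ge\ \frac{1}{1+p\log w}\left\lfloor\sqrt{\frac{w}{4ps}}\right\rfloor .
$$
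\end{theorem}

\begin{proof}
Put $n=\lfloor\sqrt{w/(4ps)}\rfloor$. We may assume $n\ge1$, and clearly $n<c$. Let $q=p^m$ be the smallest power of $p$ with $q\ge2sn$. Then $2qn<4psn^2\le w$, and in particular $m\le\log w$. Corollary~\ref{growth-against-ceiling} and Proposition~\ref{floor}(ii) give
$$
(2sn)^n\le q^n\le n!\,s^{n+1}B_w(M)^{pm}.
$$
Since $n!\le n^n$ and $s\le B_w(M)$, it follows that $2^n\le B_w(M)^{pm+1}$.
\end{proof}

Theorem~\ref{master} also applies to segments longer than $c$. This is of interest when the projective dimension is infinite, where the total rank theorems say nothing.

\begin{corollary}
\label{bounded-corollary}
Let $S$ be a Noetherian local ring of residue characteristic two, let $I$ be a proper ideal of height $c\ge2$, and put $n=c-1$. Then
$$
\sup_i\,\log\beta_i(S/I)\ \ge\ n-2\sqrt{n\log(2n)}-\log(2n).
$$
\end{corollary}

\begin{proof}
Suppose that $\beta_i(S/I)\le r$ for all $i$. Theorem~\ref{master} with $t=1$ gives
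$2^{mn}\le n^n(2^{m+1}nr)^{m+1}$ for all $m\ge1$. Equivalently,
$$
\log r\ \ge\ n-\frac{n\log(2n)}{m+1}-m-\log(2n).
$$
Take $m=\lfloor\sqrt{n\log(2n)}\rfloor$.
\end{proof}

\begin{example}
Over a singular hypersurface of dimension $c$, the residue field has Poincar\'e series $(1+z)^c/(1-z)$. All of its Betti numbers are at most $2^c$. So the leading term in Corollary~\ref{bounded-corollary} is sharp.
\end{example}

\section{EPILOGUE: Further questions}

The constants above deteriorate as $p$ grows, so reduction modulo $p$ gives no information in characteristic zero. Nor can one simply transfer the case $p=2$ of Theorem~\ref{growth-theorem}. Iyengar and Walker \cite{IW} constructed, in characteristic different from two and in dimensions $n\ge8$, complexes with nonzero finite length homology and total rank less than $2^n$.

\begin{question}
Does Question~\ref{main-question} have an affirmative answer in characteristic zero?
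\end{question}

The dependence on $g$ in Theorem~\ref{exponential-theorem}, and with it the square root in Theorem~\ref{main-theorem}, comes from the gap between the floor and the ceiling.

\begin{question}
Is there a constant $\gamma>0$, depending only on $p$, such that $B_w(M)\ge2^{\gamma w}$ for every nonzero module $M$ and every $w$ at most the height of $\Ann M$?
\end{question}

Lastly, our argument starts from $H_0$, and so it is tied to the beginning of the resolution.

\begin{question}
For an ideal of height $c$, must \emph{any} $w$ consecutive terms of $\beta_0,\ldots,\beta_c$ have a sum that is superpolynomial in $w$?
\end{question}

\section{Appendix}

\subsection{The homology of the Tate complex}
\label{tate-appendix}

Here we prove Proposition~\ref{tate-proposition}. Put
$$
\Psi(G):=\bigoplus_i\Phi H_i(G),\qquad\Omega(G):=H_N\big(T(G^{\otimes p})\big).
$$
The functor $T$ is exact. Because $X$ is bounded, $T(X)$ is acyclic whenever all its columns or all its rows are exact. The first case occurs when $X$ is acyclic. The second occurs when each term of $X$ has the form $P[C]\otimes V$.

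\medskip\noindent
{\sf Step 1. Both functors are homological.}
We claim that $\Psi$ and $\Omega$ are defined on the homotopy category of bounded flat complexes, and that they take exact triangles to exact sequences. For $\Psi$ this follows from the exactness of $\Phi$.

A quasi-isomorphism of bounded flat complexes induces one on $p$-th tensor powers, and hence on their Tate complexes. So $\Omega$ inverts homotopy equivalences. Applying this to cylinders shows that it identifies homotopic maps.

Now let $0\to G_1\to G_2\to G_3\to0$ be a termwise split exact sequence. Filter $G_2^{\otimes p}$ by the number $j$ of tensor factors lying in $G_1$. The factors of this filtration for $j=p$ and $j=0$ are $G_1^{\otimes p}$ and $G_3^{\otimes p}$. For $0<j<p$, the factor is a direct sum indexed by the $j$-element subsets of $\{1,\ldots,p\}$. The group $C$ permutes these subsets freely, so this factor has an acyclic Tate complex. Therefore $\Omega(G_1)\to\Omega(G_2)\to\Omega(G_3)$ is exact. Any two consecutive maps in an exact triangle are isomorphic, in the homotopy category, to such a sequence. This proves the claim.

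\medskip\noindent
{\sf Step 2. Construction of $\theta$.}
On $G_i^{\otimes p}$, the sign in the action of $\sigma$ is $(-1)^{i(p-1)}$, which equals $1$ in $P$. So for a cycle $x\in G_i$, the element $x^{\otimes p}$ is a cycle killed by both $\sigma-1$ and $\nu$. Placed in column $N-pi$, it defines a class $\theta(x)\in\Omega(G)$. This class is natural in $G$, and $\theta(ax)=a^p\theta(x)$ for $a\in P$.

If $y\in G_i$ is another cycle, then
$$
(x+y)^{\otimes p}-x^{\otimes p}-y^{\otimes p}=\nu z=(\sigma-1)\big((\sigma-1)^{p-2}z\big).
$$
Here $z$ is a cycle: it is the sum of one tensor word in $x$ and $y$ from each free orbit of $C$. The displayed element is thus a boundary in $T(G^{\otimes p})$, whichever column it lies in. Hence $\theta$ is additive.

If $x$ is a boundary, then it is the image of a cycle under a chain map from a shift of the contractible complex $P\xrightarrow{1}P$. By naturality, $\theta(x)=0$. So $\theta$ induces a natural $P$-linear map $\Psi(G)\to\Omega(G)$.

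\medskip\noindent
{\sf Step 3. The map $\theta$ is an isomorphism.}
First let $G$ be a free module with basis $\{e_\alpha\}$, placed in any single degree. Then $G^{\otimes p}$ is the direct sum of the trivial modules $Pe_\alpha^{\otimes p}$ and a free $P[C]$-module. So $\Omega(G)$ is free on the classes $\theta(e_\alpha)$, and $\theta$ is an isomorphism. Both functors commute with filtered colimits, so by Lazard's theorem the same holds for a flat module in a single degree.

In general, removing the top term of $G$ gives an exact triangle whose other two vertices have fewer nonzero terms. Induction on the number of nonzero terms, Step 1, and the five lemma complete the proof. \qed

\subsection{Test algebras over arbitrary local rings}
\label{test-appendix}

Here we prove Proposition~\ref{test-existence}. We use two published inputs.

The first consists of two facts about perfect rings, due in this form to Bhatt and Scholze \cite[Lemmas 3.8 and 3.16]{BS}. A universal homeomorphism of perfect schemes is an isomorphism. If $P_1$ and $P_2$ are perfect algebras over a perfect ring $P_0$, then $\Tor_i^{P_0}(P_1,P_2)=0$ for $i>0$.

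The second is Faltings' normalized length \cite{Fa}; see \cite[\S14.5]{GR} or \cite[\S2.2]{CLMST}. Let $A$ be a power series ring in $n$ variables over a perfect field of characteristic $p$, and let $A_\infty$ be its perfect closure. Consider $A_\infty$-modules killed by a power of the maximal ideal of $A$.
\begin{enumerate}
\item[$\bullet$] If $V=V_0\otimes_{A^{1/q}}A_\infty$, with $V_0$ of finite length over $A^{1/q}$, then $\lambda(V)=q^{-n}\length V_0$.
\item[$\bullet$] If $V$ is finitely generated, then $\lambda(V)$ is the infimum of $\lambda$ over the finitely presented modules that map onto $V$.
\item[$\bullet$] In general, $\lambda(V)$ is the supremum of $\lambda$ over the finitely generated submodules of $V$.
\end{enumerate}
This function is well defined and additive on short exact sequences. It remains additive if we set $\lambda=\infty$ on all other modules. Since Frobenius is an automorphism of $A_\infty$ that carries $A^{1/pq}$ onto $A^{1/q}$, the definition gives $\lambda(\Phi V)=p^n\lambda(V)$.

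\medskip\noindent
{\sf Construction.}
Let $\fq$ be a prime minimal over $I+pS$. Then $\dim(S/pS)_\fq\ge c-1\ge n$. Complete $(S/pS)_\fq$, extend its residue field to an algebraically closed field $\kappa$, and factor out a prime ideal whose quotient has dimension $n$. This gives an $S$-algebra $(R,\fm)$ that is a complete local domain of characteristic $p$ and dimension $n$, in which $IR$ is $\fm$-primary.

Let $\fb=f_1,\ldots,f_n$ generate a minimal reduction of $IR$. Then $R$ is finite over $A=\kappa[[\fb]]$. Let $P=R_\perf$ be the perfect closure of $R$, and measure $P$-modules by their normalized length over $A_\infty$. Properties (b) and (d) are clear, and the Frobenius map of $P$ is an isomorphism.

\medskip\noindent
{\sf Proof of (a).}
Bounds of this kind for perfect rings appear in \cite{BS} and \cite{As}; we include a short argument. Let $y_1,\ldots,y_e$ generate $\fm$. In the $2n$-dimensional local ring $R\,\widehat\otimes_\kappa R$, the ideal generated by the elements $y_j\otimes1-1\otimes y_j$ has analytic spread at most $2n$. So if $x_1,\ldots,x_{2n}$ are general $\kappa$-linear combinations of the $y_j$, then the elements $x_i\otimes1-1\otimes x_i$ generate an ideal with the same radical.

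Factoring out $1\otimes\fm$ shows that $(x_1,\ldots,x_{2n})$ is $\fm$-primary. Hence $R$ is finite over the power series ring $D=\kappa[[X_1,\ldots,X_{2n}]]$, where $X_i\mapsto x_i$. Moreover, the kernel of $R\otimes_DR\to R$ is nilpotent. Thus $\Spec R\to\Spec D$ is a universal homeomorphism onto its closed image, and $D_\perf\to P$ is surjective.

It follows that $P\otimes^{\mathbf L}_{D_\perf}P\simeq P$. Consequently $\Tor_i^P(V,V')=\Tor_i^{D_\perf}(V,V')$ for all $P$-modules $V$ and $V'$. This vanishes for $i>2n$, since $D_\perf$ is a filtered union of regular local rings of dimension $2n$.

\medskip\noindent
{\sf Proof of (c).}
The fraction field of $P$ is a finite extension of the perfect fraction field of $A_\infty$, and so it is separable. Let $\rho$ be its degree. Choose a basis for the extension inside $P$, and let $E\subseteq P$ be the free $A_\infty$-module that it spans. Since $A_\infty$ is normal and $P$ is integral over it, the trace form shows that the discriminant of the basis multiplies $P$ into $E$. A power $\delta$ of the discriminant is a nonzero element of $A$. Taking $q$-th roots, for any power $q$ of $p$, gives
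$$
\delta^{1/q}P\subseteq E^{1/q}\subseteq P,
$$
where $E^{1/q}$ is again free of rank $\rho$ over $A_\infty$.

Fix $\fa=(\fb)^jA$, so that $\lambda(A_\infty/\fa A_\infty)=\binom{j+n-1}{n}=:u$. Since $\dim A/(\delta)<n$, the numbers
$$
\varepsilon_q:=\lambda\big(A_\infty/(\fa,\delta^{1/q})\big)=q^{-n}\length A/(\fa^{[q]},\delta)
$$
tend to $0$ as $q\to\infty$.

Multiplication by $\delta^{1/q}$ on $E^{1/q}/\fa E^{1/q}$ factors through $P/\fa P$. Hence $\lambda(P/\fa P)\ge\rho(u-\varepsilon_q)$. Conversely, let $V\subseteq P/\fa P$ be generated by $s$ elements over $A_\infty$. Then $\delta^{1/q}V$ lies in the image of $E^{1/q}/\fa E^{1/q}$, and $\lambda(V/\delta^{1/q}V)\le s\varepsilon_q$. So $\lambda(V)\le\rho u+s\varepsilon_q$. Letting $q\to\infty$ in both estimates gives $\lambda(P/\fa P)=\rho u$.

Finally, multiplication by $\delta^{1/q}$ on $P$ factors through $E^{1/q}$, on which $\fb$ is a regular sequence. So for $i>0$, the module $H_i(\fb;P)$ is killed by $(\fb)$ and by every $\delta^{1/q}$. A submodule with $s$ generators then has $\lambda\le s\varepsilon_q$ for all $q$. Therefore $\lambda(H_i(\fb;P))=0$. \qed

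\end{document}
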